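\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\op}{\operatorname}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\ba}{\backslash}
\newcommand{\br}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\su}{\mathsf u}
\newcommand{\m}{\mathsf m}
\newcommand{\ii}{\mathrm i}
\newcommand{\inte}{\op{int}}

\begin{document}

\title[An unconditional Hopf-Tsuji-Sullivan dichotomy]{An unconditional Hopf-Tsuji-Sullivan dichotomy in higher rank}
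\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hopf-Tsuji-Sullivan dichotomy for every Zariski dense discrete subgroup of a semisimple real algebraic group and every direction in the closed positive Weyl chamber. This removes the balancedness and positivity hypotheses from the theorem of Burger, Landesberg, Lee and Oh, and extends it to the walls. We also remove the balancedness hypothesis from the dichotomy of Kim, Oh and Wang for subspace flows of transverse groups. Finally, we show that for general Zariski dense subgroups the dichotomy becomes false when a direction is replaced by the whole chamber.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected semisimple real algebraic group, $(X,d)$ its symmetric space with base point $o$, and $\Ga<G$ a Zariski dense discrete subgroup. Suppose first that $G$ has rank one and that $\nu$ is a $\Ga$-conformal measure of dimension $\delta$ on $\partial X$. The classical Hopf-Tsuji-Sullivan dichotomy (\cite{Su}, \cite{AS}, \cite{Ro}) is governed by the series $\sum_{\ga\in\Ga}e^{-\delta d(o,\ga o)}$. If it diverges, then $\nu$-almost every point is a conical limit point and the geodesic flow is conservative and ergodic. If it converges, then the conical limit set is null and the flow is completely dissipative and non-ergodic.

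\subsection*{The dichotomy in higher rank}
From now on $\op{rank}G\ge2$. Let $P=MAN$ be a minimal parabolic subgroup and $\F=G/P$. We write $\fa^+\subset\fa=\op{Lie}A$ for the closed positive Weyl chamber, $\mu:G\to\fa^+$ for the Cartan projection, $\ii$ for the opposition involution and $\beta$ for the $\fa$-valued Busemann function. Given $\psi\in\fa^*$, a Borel probability measure $\nu_\psi$ on $\F$ is \emph{$(\Ga,\psi)$-conformal} if
$$\frac{d\ga_*\nu_\psi}{d\nu_\psi}(\xi)=e^{\psi(\beta_\xi(e,\ga))}\qquad\text{for all }\ga\in\Ga .$$
A pair $(\nu_\psi,\nu_{\psi\circ\ii})$ of conformal measures determines an $A$-invariant Bowen-Margulis-Sullivan measure $\m_\psi$ on $\Ga\ba G/M$. For $\su\in\fa^+-\{0\}$ and $R>0$, put
\begin{align*}
\La_\su&=\{gP\in\F:\ \Ga g\exp(t\su)\text{ accumulates in $\Ga\ba G$ as }t\to+\infty\},\\
\Ga_{\su,R}&=\{\ga\in\Ga:\ \|\mu(\ga)-t\su\|<R\text{ for some }t\ge0\}.
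\end{align*}

Burger, Landesberg, Lee and Oh \cite[Thm. 1.4]{BLLO} studied the flow $\exp(t\su)$ for $\su\in\inte\fa^+$. They proved that it is conservative if and only if it is ergodic, if and only if $\max(\nu_\psi(\La_\su),\nu_{\psi\circ\ii}(\La_{\ii(\su)}))>0$. They also proved that these conditions force the Poincar\'e series over some $\Ga_{\su,R}$ to diverge. For the converse they assumed that $\psi(\su)>0$ and that $\m_\psi$ is \emph{$\su$-balanced}. The latter means that the integrals $\int_0^T\m_\psi(\mathcal O\cap\mathcal O\exp(t\su))\,dt$ grow at comparable rates for different bounded sets $\mathcal O$. They verified it for Anosov subgroups using local mixing.

Our main theorem has neither hypothesis, and it allows $\su$ to lie on a wall. Let $G_\su$ be the product of the compact simple factors of $G$ and of those simple factors in which $\su$ has a non-zero component. Thus $G_\su=G$ if $\su\in\inte\fa^+$ or if $G$ is simple.

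\begin{theorem}\label{main}
Let $\Ga<G$ be a Zariski dense discrete subgroup and $\psi\in\fa^*$. Let $\nu_\psi$ and $\nu_{\psi\circ\ii}$ be $(\Ga,\psi)$ and $(\Ga,\psi\circ\ii)$-conformal measures. For every $\su\in\fa^+-\{0\}$, the following are equivalent:
\begin{enumerate}
\item $\sum_{\ga\in\Ga_{\su,R}}e^{-\psi(\mu(\ga))}=\infty$ for some $R>0$ (resp. $<\infty$ for all $R>0$);
\item $\nu_\psi(\La_\su)=1$ (resp. $\nu_\psi(\La_\su)=0$);
\item $\nu_{\psi\circ\ii}(\La_{\ii(\su)})=1$ (resp. $\nu_{\psi\circ\ii}(\La_{\ii(\su)})=0$);
\item $(\Ga\ba G/M,\{\exp(t\su)\},\m_\psi)$ is conservative (resp. completely dissipative).
\end{enumerate}
Moreover, the flow is ergodic if and only if the first case holds and $\Ga G_\su$ is dense in $G$.
\end{theorem}

\begin{Rmk}
\begin{enumerate}
\item For $\su\in\inte\fa^+$, it follows that all seven conditions of \cite[Thm. 1.4]{BLLO} are equivalent, with no additional assumption.
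\item The equivalence of (1) and (2) does not require $\nu_{\psi\circ\ii}$ to exist.
\item When $\Ga$ is a lattice and $\m_\psi$ is the Haar measure, the last assertion reduces to Moore's ergodicity criterion.
\end{enumerate}
\end{Rmk}

The divergent case is rigid. Let $P_\su\supset P$ be the parabolic subgroup defined by $\su$, and let $2\rho$ be the sum of the positive roots, counted with multiplicity.

\begin{theorem}\label{rigid}
Let $\nu_\psi$ be a $(\Ga,\psi)$-conformal measure and $\su\in\fa^+-\{0\}$. Suppose that $\sum_{\ga\in\Ga_{\su,R}}e^{-\psi(\mu(\ga))}=\infty$ for some $R$, and that $\Ga G_\su$ is dense in $G$. Then:
\begin{enumerate}
\item the conditional measures of $\nu_\psi$ on the fibers of $\F\to G/P_\su$ are the Lebesgue measures;
\item $\langle\psi-2\rho,\alpha\rangle=0$ for each simple root $\alpha$ with $\alpha(\su)=0$;
\item $\nu_\psi$ is the only $(\Ga,\psi)$-conformal measure on $\F$.
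\end{enumerate}
\end{theorem}

\subsection*{The case of transverse subgroups}
Let $\theta$ be a non-empty set of simple roots. Kim, Oh and Wang \cite[Thms. 1.1 and 1.3]{KOW} proved a dichotomy for $\theta$-transverse subgroups in which $\br\su$ is replaced by any subspace $W$ of $\fa_\theta=\bigcap_{\alpha\notin\theta}\ker\alpha$. They too assume balancedness in order to pass from divergence to recurrence. It was known to be unnecessary for $W=\fa_\theta$ (\cite{LO}, \cite{CZZ}, \cite{KOW2}); see \cite{KZ2} for a recent version on $\Ga\ba G/M$. We remove it for all $W$. The notation is recalled in Section \ref{sec.tr}.

\begin{theorem}\label{trans}
Let $\Ga<G$ be a Zariski dense $\theta$-transverse subgroup, $\psi\in\fa_\theta^*$, and $\nu$ a $(\Ga,\psi)$-conformal measure on $\F_\theta$. Let $W<\fa_\theta$ be a non-zero subspace. If $\sum_{\ga\in\Ga_{W,R}}e^{-\psi(\mu_\theta(\ga))}=\infty$ for some $R>0$, then $\nu(\La_\theta^W)=1$. Otherwise $\nu(\La_\theta^W)=0$.
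\end{theorem}

\subsection*{The case of the full Weyl chamber}
In view of these results, one would like a dichotomy for all Zariski dense groups and all subspaces. The most natural case is $W=\fa$. It concerns the full Poincar\'e series and the conical limit set $\La_{\mathsf{con}}$, which consists of the points $gP$ such that $\Ga g\exp(v)$ accumulates as $v\to\infty$ in $\fa^+$. We show that this dichotomy is false, even if one stays away from the walls.

\begin{theorem}\label{counter}
Let $G=\op{SL}_3(\br)\times\op{SL}_3(\br)$. There exist a finitely generated Zariski dense discrete subgroup $\Ga<G$, a form $\psi\in\fa^*$, a $(\Ga,\psi)$-conformal measure $\nu$ supported on the limit set, and a closed cone $\cC\subset\inte\fa^+\cup\{0\}$ such that
$$\sum_{\ga\in\Ga,\ \mu(\ga)\in\cC}e^{-\psi(\mu(\ga))}=\infty\qquad\text{and}\qquad\nu(\La_{\mathsf{con}})=0.$$
\end{theorem}

We leave two questions open. We do not know whether such an example exists with $G$ simple. For $G$ simple, we also do not know whether the first case of Theorem \ref{main} can occur on a wall when $\Ga$ is not a lattice; compare \cite{FL}.

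\subsection*{On the proofs}
Balancedness enters \cite{BLLO} and \cite{KOW} through a second moment estimate that compares tubes of different widths. We replace this estimate by a last exit decomposition, a classical device for Markov chains. For Kleinian groups, related arguments go back to Thurston and Tukia (see \cite[Ch. 8]{Ni}, \cite{Tu}).

On a wall, the centralizer of the flow is not compact modulo $A$, and $\m_\psi$ is not known in advance to be invariant under it. We handle this with an invariance principle for measurable equivariant maps (Proposition \ref{inv}). Its proof uses the covering and transitivity group arguments of \cite[Secs. 3, 4]{BLLO}. It is close in spirit to the product lemma of Einsiedler and Katok \cite{EK}, and to the continuity of measurable maps along conical sequences in \cite{KZ2}. Theorem \ref{counter} imitates a random walk on $\mathbb Z$ with positive drift and infinite variance.

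\subsection*{Organization}
Section 2 fixes notation. Section 3 relates the directional Poincar\'e series to $\La_\su$. Section 4 contains the invariance principle and the proof of Theorem \ref{rigid}. Theorems \ref{main}, \ref{trans} and \ref{counter} are proved in Sections 5, 6 and 7 respectively.

\section{Preliminaries}

Let $K$ be the stabilizer of $o$, so that $d(o,go)=\|\mu(g)\|$, and let $w_0\in K$ represent the longest Weyl element. For $g\in G$, put $g^+=gP$ and $g^-=gw_0P$. The Iwasawa cocycle is defined by $gk\in K\exp(\sigma(g,k^+))N$ for $k\in K$, and
$$\beta_\xi(g,h)=\sigma(g^{-1},\xi)-\sigma(h^{-1},\xi).$$
In particular $\sigma(g,\zeta)=\beta_{g\zeta}(e,g)$. Both $\|\mu(g)-\mu(h)\|$ and $\|\beta_\xi(g,h)\|$ are at most $d(go,ho)$. Hence, for $k\in K$ and $v\in\fa^+$,
\begin{equation}\label{near}
d(ke^vo,go)<r\ \Longrightarrow\ \|\mu(g)-v\|<r\ \text{ and }\ \|\beta_{k^+}(e,g)-\mu(g)\|<2r.
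\end{equation}
We write $f\ll g$ if $f\le Cg$ for a constant $C$, and $f\asymp g$ if $f\ll g\ll f$.

\subsection*{Limit set and conformal measures}
An element $hme^vh^{-1}$, with $h\in G$, $m\in M$ and $v\in\inte\fa^+$, is called loxodromic, and $v$ is its Jordan projection.

\begin{theorem}[Benoist \cite{Be1}, \cite{Be2}]\label{ben}
There is a unique $\Ga$-minimal closed subset $\La\subset\F$. It contains $h^{\pm}$ for each loxodromic $hme^vh^{-1}\in\Ga$. The Jordan projections of the loxodromic elements of $\Ga$ generate a dense subgroup of $\fa$.
\end{theorem}

The set $\La$ is Zariski dense. So is each non-empty relatively open subset of $\La$, since finitely many of its translates cover $\La$. The support of a conformal measure contains $\La$, so non-empty Zariski open sets have positive measure.

Put $w(\ga)=e^{-\psi(\mu(\ga))}$. A measure $\nu$ is $(\Ga,\psi)$-conformal exactly when
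\begin{equation}\label{conf}
\nu(\ga E)=\int_Ee^{-\psi(\sigma(\ga,\zeta))}\,d\nu(\zeta)\qquad\text{for all $\ga\in\Ga$ and Borel $E\subset\F$.}
\end{equation}
The Hopf map $gM\mapsto(g^+,g^-,\beta_{g^+}(e,g))$ is a diffeomorphism of $G/M$ onto $\F^{(2)}\times\fa$, where $\F^{(2)}$ is the set of transverse pairs. The measure $\m_\psi$ is a non-zero $A$-invariant Radon measure. Its lift to $G/M$ has a positive continuous density with respect to $\nu_\psi\otimes\nu_{\psi\circ\ii}\otimes\op{Leb}$ \cite[Sec. 4]{BLLO}. We use nothing else about it.

\subsection*{The parabolic subgroup of a direction}
Fix a unit vector $\su\in\fa^+$ and put $a_t=\exp(t\su)$. Let $L$ be the centralizer of $\su$. Let $U$ and $\bar U$ be the unipotent subgroups corresponding to the positive and negative eigenvalues of $\op{ad}\su$. Then $P_\su=LU$, and we put $\bar P_\su=L\bar U$ and $\F_\su=G/P_\su$. There are projections
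$$\pi:\F\to\F_\su,\quad g^+\mapsto gP_\su,\qquad\qquad\bar\pi:\F\to G/\bar P_\su,\quad g^-\mapsto g\bar P_\su .$$
Let $S$ be the connected subgroup with Lie algebra $[\fl,\fl]$. Then $L=MAS$, and $MS$ is a closed normal subgroup of $L$ with abelian quotient. The group $K\cap S$ acts transitively on $P_\su/P$. By Lebesgue measure on a fiber $kP_\su/P$, $k\in K$, we mean the translate by $k$ of the $(K\cap S)$-invariant probability measure.

For $g\in G$, the set $\cC_g=g\bar UP_\su$ is Zariski open in $\F_\su$. For $x\in\cC_g$, let $s_g(x)$ be the unique element of $g\bar U$ with $s_g(x)P_\su=x$. It depends continuously on $(g,x)$.

\subsection*{Shadows}
The curves $t\mapsto ga_to$ are unit speed geodesics. If $gP_\su=hP_\su$, the corresponding rays are asymptotic, so convexity of the distance function gives
\begin{equation}\label{asym}
d(ga_to,ha_to)\le d(go,ho)\qquad\text{for }t\ge0.
\end{equation}
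For $\xi=k^+$ with $k\in K$, put $\xi(t)=ka_to$; this depends only on $\pi(\xi)$. For $\ga\in\Ga$ and $r>0$, define
$$O_r(\ga)=\{\xi\in\F:\ d(\xi(t),\ga o)<r\text{ for some }t\ge0\},\qquad D_r(\ga)=\ga^{-1}O_r(\ga).$$
By \eqref{asym}, $\La_\su$ is a $\Ga$-invariant union of fibers of $\pi$, and
\begin{equation}\label{limsup}
\La_\su=\bigcup_{r\in\mathbb N}\{\xi:\ \xi\in O_r(\ga)\text{ for infinitely many }\ga\in\Ga\}.
\end{equation}

\begin{lemma}\label{chart}
Let $Q\subset G$ and $C\subset\bar U$ be compact. There is $r>0$ such that, whenever $\ga g=ha_t$ with $\ga\in\Ga$, $g,h\in Q$ and $t\ge0$, we have $\pi^{-1}(gCP_\su)\subset D_r(\ga)$.
\end{lemma}

\begin{proof}
For $\bar n\in C$, the element $h'=ha_t\bar na_{-t}$ lies in a compact set depending only on $Q$ and $C$, and $h'a_t=\ga g\bar n$. If $\pi(\xi)=\ga g\bar nP_\su=h'P_\su$, then \eqref{asym} gives $d(\xi(t),\ga o)\le d(o,h'o)+d(g\bar no,o)$. The right side is bounded.
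\end{proof}

\section{Directional Poincar\'e series}

The goal of this section is the following proposition.

\begin{prop}\label{exit}
Let $\nu$ be a $(\Ga,\psi)$-conformal measure. If $\sum_{\ga\in\Ga_{\su,R}}w(\ga)=\infty$ for some $R$, then $\nu(\La_\su)=1$. Otherwise $\nu(\La_\su)=0$.
\end{prop}

We isolate the three properties of shadows that it needs. The first two are a form of the shadow lemma \cite{Qu}.

\begin{lemma}\label{axioms}
For every $(\Ga,\psi)$-conformal measure $\nu$, the following hold.
\begin{enumerate}
\item[(S1)] If $D_r(\ga)\ne\emptyset$, then $\ga\in\Ga_{\su,r}$. For Borel $E\subset D_r(\ga)$, we have $\nu(\ga E)\asymp w(\ga)\nu(E)$, with constants depending only on $r$ and $\psi$.
\item[(S2)] For each $R$ there are $r,c>0$ with $\nu(D_r(\ga))\ge c$ for all $\ga\in\Ga_{\su,R}$.
\item[(S3)] For each $r$ there is $r'$ such that, if $\xi\in O_r(\ga)\cap O_r(\ga')$, then $\ga^{-1}\xi\in O_{r'}(\ga^{-1}\ga')$, possibly after exchanging $\ga$ and $\ga'$.
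\end{enumerate}
\end{lemma}

\begin{proof}
(S1) follows from \eqref{near} and \eqref{conf}.

For (S2), let $Q=\{g:d(o,go)\le R\}$. Write $\ga\in\Ga_{\su,R}$ as $k_1e^{\mu(\ga)}k_2$, and choose $t\ge0$ with $\|\mu(\ga)-t\su\|<R$. Then $\ga g=k_1a_t$ for $g=k_2^{-1}e^{t\su-\mu(\ga)}\in Q$. By Lemma \ref{chart}, it suffices to find a compact set $C\subset\bar U$ with $\inf_{g\in Q}\pi_*\nu(gCP_\su)>0$. If there were none, we could find balls $C_j$ exhausting $\bar U$ and $g_j\to g$ with $\pi_*\nu(g_jC_jP_\su)\to0$. Every point of $\cC_g$ lies in $g_jC_jP_\su$ for large $j$. Fatou's lemma would then give $\pi_*\nu(\cC_g)=0$, which is impossible.

For (S3), let $d(\xi(t),\ga o)<r$ and $d(\xi(t'),\ga'o)<r$. We may assume $t\le t'$. Choose $g$ with $go=\ga o$ and $g^+=\xi$. By \eqref{asym}, $d(ga_{t'-t}o,\xi(t'))<r$. Hence $\ga^{-1}\xi\in O_{2r}(\ga^{-1}\ga')$.
\end{proof}

\subsection*{Proof of Proposition \ref{exit}}
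If all the series converge, then $\sum_\ga\nu(O_r(\ga))<\infty$ for each $r$ by (S1). So $\nu(\La_\su)=0$ by \eqref{limsup} and the Borel-Cantelli lemma.

It remains to show that $\nu(\La_\su)<1$ forces all the series to converge. The normalized restriction of $\nu$ to $\F-\La_\su$ is again conformal, so we may assume that $\nu(\La_\su)=0$. (This standard reduction also appears in \cite[Sec. 2]{KZ1}.) Fix $R$, take $r$ and $c$ from (S2), and then take $r'$ from (S3). By \eqref{limsup}, there is a finite set $\Sigma\subset\Ga$ such that
$$E=\F-\bigcup_{h\in\Ga-\Sigma}O_{r'}(h)\qquad\text{satisfies}\qquad\nu(E)>1-c/2.$$
For $\ga\in\Ga_{\su,R}$, put $B_\ga=\ga(D_r(\ga)\cap E)$. These are points whose rays leave the orbit for good shortly after passing $\ga o$. By (S1) and (S2), $\nu(B_\ga)\gg w(\ga)$.

Suppose that $\xi\in B_\ga\cap B_{\ga'}$. By (S3), up to exchanging $\ga$ and $\ga'$, the point $\ga^{-1}\xi\in E$ lies in $O_{r'}(\ga^{-1}\ga')$. Thus $\ga^{-1}\ga'\in\Sigma\cup\Sigma^{-1}$. No point therefore lies in more than $2\,\#\Sigma$ of the sets $B_\ga$, and
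$$\sum_{\ga\in\Ga_{\su,R}}w(\ga)\ll\sum_{\ga\in\Ga_{\su,R}}\nu(B_\ga)\le2\,\#\Sigma<\infty.\eqno\qed$$

\section{An invariance principle}

The kernel of the action of $G$ on $X$ is a compact subgroup of $M$. Dividing by it does not affect Theorems \ref{main} and \ref{rigid}. In this section and the next, we may therefore assume that $G$ is adjoint and has no compact factors. Then $G=G_1\times G_2$ with $G_1=G_\su$. Accordingly $L=L_1\times G_2$, $S=S_1\times G_2$ and $U,\bar U\subset G_1$.

Let $\nu$ be a $(\Ga,\psi)$-conformal measure, and put $\lambda=\pi_*\nu$.

\begin{prop}\label{inv}
Suppose that $\nu(\La_\su)=1$ and that $\Ga$ projects densely to $G_2$. Let $P_\su$ act continuously on a compact metric space $Z$, with $U$ and $\{a_t\}$ acting trivially. Let $Y\subset\F_\su$ be a $\Ga$-invariant conull Borel set, and let $\Phi:\{g\in G:gP_\su\in Y\}\to Z$ be a Borel map with
$$\Phi(\ga gp)=p^{-1}\Phi(g)\qquad\text{for all }\ga\in\Ga,\ p\in P_\su.$$
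Then there is $z\in Z$ such that $\Phi(g)\in Lz$ for $\lambda$-a.e. $gP_\su$, and such that the stabilizer $H$ of $z$ in $L$ satisfies $S\subset H$ and $HM=L$.
\end{prop}

We first need a differentiation lemma. For regular $\su$ it is essentially contained in \cite[Sec. 3]{BLLO}.

\begin{lemma}\label{diff}
Let $f:\F_\su\to Z$ be a Borel map to a compact metric space. For $\nu$-a.e. $\xi$ and every $r>0$,
$$\int_{D_r(\ga)}d_Z\bigl(f(\pi(\ga\zeta)),f(\pi(\xi))\bigr)\,d\nu(\zeta)\to0\qquad\text{as $\ga\to\infty$ with $\xi\in O_r(\ga)$.}$$
\end{lemma}

\begin{proof}
Embedding $Z$ in $[0,1]^{\mathbb N}$, we reduce to real valued $f$. It suffices to treat each integer $r$ separately. By (S1), the integral is comparable to $w(\ga)^{-1}\int_{O_r(\ga)}|f\circ\pi-f(\pi(\xi))|\,d\nu$, and $\nu(O_r(\ga))\ll w(\ga)$.

Put $T_\ga=d(o,\ga o)$. If $\xi\in O_r(\ga)$, then $d(\xi(T_\ga),\ga o)<2r$. By convexity,
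\begin{equation}\label{thin}
d(\xi(t),\xi'(t))\le4rt/T_\ga\qquad\text{for }\xi,\xi'\in O_r(\ga),\ 0\le t\le T_\ga .
\end{equation}
The map $\pi(\xi)\mapsto\xi(1)$ embeds $\F_\su$ in $X$. So the diameter of $\pi(O_r(\ga))$ tends to zero, which proves the lemma for continuous $f$.

By \eqref{thin}, if $O_r(\ga')$ meets $O_r(\ga)$ and $T_\ga\le T_{\ga'}$, then $O_r(\ga')\subset O_{6r}(\ga)$. Given $\varphi\in L^1(\nu)$ and $\e>0$, consider the $\ga$ with $\int_{O_r(\ga)}|\varphi|\,d\nu>\e w(\ga)$. Select a disjoint subfamily of their shadows greedily, in order of increasing $T_\ga$. The union of all these shadows then has measure at most
$$\sum_{\ga\text{ selected}}\nu(O_{6r}(\ga))\ll\sum_{\ga\text{ selected}}w(\ga)\le\e^{-1}\|\varphi\|_1 .$$
This maximal inequality and the density of $C(\F_\su)$ in $L^1(\lambda)$ give the general case.
\end{proof}

\subsection*{Proof of Proposition \ref{inv}}
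Call $g\in G$ \emph{good} if $\Phi\circ s_g$ is $\lambda$-a.e. constant on $\cC_g$, and denote the constant by $\phi(g)$. It is well defined because $\lambda(\cC_g)>0$. If $g$ is good, then so is $\ga g\bar n\ell$ for all $\ga\in\Ga$, $\bar n\in\bar U$, $\ell\in L$, and
\begin{equation}\label{equiv}
\phi(\ga g\bar n\ell)=\ell^{-1}\phi(g).
\end{equation}
If $g_j\to g$ and $x\in\cC_g\cap Y$, then $s_{g_j}(x)=s_g(x)p_j$ with $p_j\to e$ in $P_\su$. Hence
\begin{equation}\label{cont}
\Phi(s_{g_j}(x))\to\Phi(s_g(x)).
\end{equation}
In particular, the set of good elements is closed.

\smallskip
\noindent\emph{Step 1: every $g$ with $g\bar P_\su\in\bar\pi(\La)$ is good.}
By the above and Theorem \ref{ben}, it suffices to find one good element. Let $f=\Phi\circ s_e$ on $\cC_e\cap Y$, extended by a constant elsewhere. Choose $\xi\in\La_\su$ satisfying Lemma \ref{diff} for $f$, with $x_0=\pi(\xi)\in\cC_e\cap Y$. Put $h=s_e(x_0)\in\bar U$. Since $h^+\in\La_\su$, there are $t_j\to+\infty$ and $\ga_j\in\Ga$ such that $g_j=\ga_j^{-1}ha_{t_j}$ converges to some $g$.

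For $x\in\cC_{g_j}\cap Y$ we have $\ga_js_{g_j}(x)=s_e(\ga_jx)a_{t_j}$, and hence $\Phi(s_{g_j}(x))=f(\ga_jx)$. Let $B\subset\cC_g$ be compact. There is a compact set $C\subset\bar U$ containing $e$ such that $B\subset g_jCP_\su$ for large $j$. Lemma \ref{chart} provides $r$ such that $\pi^{-1}(B)\subset D_r(\ga_j)$ and $\xi\in O_r(\ga_j)$ for large $j$. Therefore
$$\int_Bd_Z\bigl(\Phi(s_{g_j}(x)),f(x_0)\bigr)\,d\lambda(x)\to0 .$$
By \eqref{cont}, $\Phi\circ s_g=f(x_0)$ a.e. on $B$. So $g$ is good.

\smallskip
\noindent\emph{Step 2: holonomy.}
If $g$ and $g'$ are good, then
\begin{equation}\label{hol}
\phi(g')=\bigl(s_{g'}(x)^{-1}s_g(x)\bigr)\,\phi(g)\qquad\text{for all }x\in\cC_g\cap\cC_{g'}\cap\pi(\La).
\end{equation}
Indeed, this holds for a.e. $x\in\cC_g\cap\cC_{g'}$ by the equivariance of $\Phi$, and so on the support of $\lambda$ by continuity. Such points $x$ exist because $\La$ is Zariski dense.

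Fix $g$ with $g^\pm\in\La$. Put $z=\phi(g)$ and let $H$ be its stabilizer in $L$. By \eqref{hol}, $\phi$ takes values in $Lz$. The sets $\cC_{\ga g}$, $\ga\in\Ga$, cover $\F_\su$ by the Zariski density of $\Ga$. Hence $\Phi(g')\in Lz$ for a.e. $g'P_\su$.

\smallskip
\noindent\emph{Step 3: $S_1\subset H$.}
For $(n,\bar n)\in U\times\bar U$ near the identity, define $\ell(n,\bar n)\in L_1$ by $n^{-1}\bar n\in\bar U\,\ell(n,\bar n)\,U$. This is a rational map, regular near the identity. Suppose that
\begin{equation}\label{adm}
gn\bar P_\su\in\bar\pi(\La)\qquad\text{and}\qquad g\bar nP_\su\in\pi(\La).
\end{equation}
Apply \eqref{hol} with $g'=gn$. The choice $x=gP_\su$ gives $\phi(gn)=z$. The choice $x=g\bar nP_\su$ then gives $\ell(n,\bar n)\in H$.

Let $H_1$ be the identity component of the closed subgroup $H\cap L_1$. If $(n,\bar n)$ satisfies \eqref{adm} and is close enough to the identity, then $\ell(n,\bar n)\in H_1$. These pairs are Zariski dense in $U\times\bar U$, since non-empty open subsets of $\La$ are Zariski dense. So the Zariski closure $H_1'$ of $H_1$ contains $\ell(n,\bar n)$ for all $(n,\bar n)$ near the identity.

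Let $\fg_c$ be the $c$-eigenspace of $\op{ad}\su$. For $c>0$, $V\in\fg_c$ and $V'\in\fg_{-c}$, the element $\ell(e^{-tV},e^{tV'})$ is the $L$-component of $e^{-tV'}e^{tV}e^{tV'}e^{-tV}$. It therefore equals $\exp(t^2[V,V']+O(t^3))$. Hence $\op{Lie}H_1'$ contains $\fl'=\sum_{c>0}[\fg_c,\fg_{-c}]$. Now $\fl'\oplus\bigoplus_{c\ne0}\fg_c$ is an ideal of $\op{Lie}G_1$ meeting every simple factor. So $\fl'=\op{Lie}L_1$. By Chevalley's theorem \cite[Cor. 7.9]{Bo}, the Lie algebras of a connected linear Lie group and of its Zariski closure have the same derived algebra. Thus $S_1\subset H_1$.

\smallskip
\noindent\emph{Step 4: $S\subset H$.}
Apply \eqref{hol} with $g'=\ga g$. Since $U,\bar U\subset G_1$, we find an element of $H$ with the same $G_2$-component as $g^{-1}\ga^{-1}g$. So $H$ projects densely to $G_2$. As $G_2$ is connected and perfect, the same is true of the finite index subgroup $H\cap L^\circ$ and of its commutator subgroup. The latter lies in $S=S_1\times G_2$. Since $H$ is closed and contains $S_1$, it contains $S$.

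\smallskip
\noindent\emph{Step 5: $HM=L$.}
By Step 4, $HM=HMS$ is a closed subgroup of $L$. Let $\ga=hme^vh^{-1}\in\Ga$ be loxodromic. Then $h$ is good, and \eqref{equiv} shows that $me^v$ fixes $\phi(h)\in Lz$. So $H$ contains an $L$-conjugate of $me^v$. As $L/MS$ is abelian, $e^v\in HM$. Theorem \ref{ben} now gives $A\subset HM$, and hence $HM=L$. \qed

\subsection*{Proof of Theorem \ref{rigid}}
Let $\nu=\nu_\psi$. By Proposition \ref{exit}, $\nu(\La_\su)=1$.

(1) For $g\in G$ and a probability measure $\eta$ on $\F$, let $g\star\eta$ be the normalization of $g_*(e^{-\psi(\sigma(g,\cdot))}\eta)$. This is a continuous action of $G$, and on $K$ it is the usual push-forward. Disintegrate $\nu=\int\nu_x\,d\lambda(x)$ over $\F_\su$. By \eqref{conf} and the uniqueness of disintegrations, $\ga\star\nu_x=\nu_{\ga x}$ for all $\ga\in\Ga$ and a.e. $x$.

Let $Z$ be the space of probability measures on $P_\su/P$. Each element of $U\{a_t\}$ fixes $P_\su/P$ pointwise and has constant cocycle there, so it acts trivially on $Z$. Apply Proposition \ref{inv} to $\Phi(g)=g^{-1}\star\nu_{gP_\su}$. Since $S$ is normal in $L$, it fixes every point of $Lz$. But the only point of $Z$ fixed by $K\cap S$ is the Lebesgue measure. Hence $z$ is the Lebesgue measure and $\nu_{kP_\su}=k_*z$ for a.e. $kP_\su$, $k\in K$.

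(2) Since $S$ fixes $z$, the normalizing factor $s\mapsto\int e^{-\psi(\sigma(s,\cdot))}dz$ is a character of $S$, and so equals $1$. The Jacobian of $s\in S$ with respect to $z$ is therefore $e^{-\psi(\sigma(s,\cdot))}$. Take $s=e^v$ with $v\in\fa\cap[\fl,\fl]$ and evaluate at the fixed point $e^+$. We find that $\psi(v)$ is the sum of $\alpha(v)$ over the positive roots $\alpha$ of $L$, with multiplicity. This sum is $2\rho(v)$, because $\op{ad}v$ has trace zero on $\op{Lie}U$. The space $\fa\cap[\fl,\fl]$ contains the coroots of the simple roots vanishing on $\su$, so (2) follows.

(3) Let $\nu'$ be another $(\Ga,\psi)$-conformal measure and put $\nu''=(\nu+\nu')/2$. By (1), applied to $\nu$ and $\nu''$, the $\Ga$-invariant function $d\nu/d\nu''$ factors through $\pi$. Apply Proposition \ref{inv} to $\nu''$, with the trivial action on $Z=[0,2]$. It shows that this function is constant, so $\nu=\nu'$. \qed

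\section{Hopf's argument for all directions}

We now prove Theorem \ref{main}. Since $\mu(\ga^{-1})=\ii(\mu(\ga))$, inversion identifies the series for $(\psi,\su)$ with the series for $(\psi\circ\ii,\ii(\su))$. So (1), (2) and (3) are equivalent by Proposition \ref{exit}, and exactly one of the two cases occurs.

Give $G$ a left invariant and right $K$-invariant Riemannian metric. Fix a positive Lipschitz function $f_0\in L^1(\m_\psi)$, for instance a rapidly convergent sum of compactly supported ones. We regard functions on $\Ga\ba G/M$ as functions on $G$.

\subsection*{Conservativity}
If $g^+\in\La_\su$, then
\begin{equation}\label{infty}
\int_0^\infty f_0(ga_t)\,dt=\infty .
\end{equation}
In the first case this holds $\m_\psi$-almost everywhere, so the flow is conservative \cite{Kr}.

In the second case, $g^+\notin\La_\su$ and $g^-\notin\La_{\ii(\su)}$ for a.e. $g$. Almost every orbit then leaves each compact set in both time directions, so the flow is completely dissipative. This proves the equivalence with (4).

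A completely dissipative ergodic flow is carried by a single orbit. Every orbit of $\{a_t\}$ is $\m_\psi$-null, because $\dim\fa\ge2$. So the flow is not ergodic in the second case.

\subsection*{Ergodicity}
Assume that the first case holds and that $\Ga$ projects densely to $G_2$. For a compactly supported Lipschitz function $f$ and $g^+\in\La_\su$, put
$$F(g)=\limsup_{T\to\infty}\frac{\int_0^Tf(ga_t)\,dt}{\int_0^Tf_0(ga_t)\,dt}.$$
By Hopf's ratio ergodic theorem \cite{Kr}, $F$ is a.e. the conditional expectation of $f/f_0$ on the invariant $\sigma$-algebra, with respect to $f_0\,\m_\psi$. As such functions $f$ are dense in $L^1(\m_\psi)$, it suffices to show that $F$ is a.e. constant.

The function $F$ is bounded, Borel, left $\Ga$-invariant and right $M$-invariant. By \eqref{infty}, it is right $\{a_t\}$-invariant. It is also right $U$-invariant, since $d(gna_t,ga_t)$ decays exponentially for $n\in U$.

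Let $Z$ be the set of $\{a_t\}$-invariant elements of $L^\infty(L/M)$ of norm at most $\sup|F|$. With the weak$^*$ topology it is compact and metrizable, and $L$ acts continuously on it by left translation. Define
$$\Phi(g)=\bigl(\ell M\mapsto F(g\ell)\bigr)\in Z\qquad\text{for }gP_\su\in\pi(\La_\su).$$
Proposition \ref{inv} applies. As $H$ is transitive on $L/M$, the function $z$ is a constant. Hence, for $\pi_*\nu_\psi$-a.e. $gP_\su$, we have $F=z$ Haar-almost everywhere on $gL$.

Now apply Theorem \ref{rigid}(1) to $(\nu_\psi,\su)$ and to $(\nu_{\psi\circ\ii},\ii(\su))$. The conditional measures of $\nu_\psi$ along $\pi$, and those of $\nu_{\psi\circ\ii}$ along $\bar\pi$, are smooth. The Hopf map sends $gL/M$ diffeomorphically onto
$$\Bigl(\F^{(2)}\cap\bigl(\pi^{-1}(gP_\su)\times\bar\pi^{-1}(g\bar P_\su)\bigr)\Bigr)\times\fa .$$
So the conditional measures of $\m_\psi$ on the sets $gL/M$ are in the Haar class. By Fubini's theorem, $F=z$ holds $\m_\psi$-almost everywhere.

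\subsection*{Necessity of the density condition}
Suppose that the flow is ergodic, and let $\Delta$ be the closure of the projection of $\Ga$ to $G_2$. The continuous map $\Ga\ba G/M\to\Delta\ba G_2/(M\cap G_2)$ is invariant under the flow. It is therefore constant on the support of $\m_\psi$, which is $A$-invariant. Hence
$$g_2(A\cap G_2)\subset\Delta g_2(M\cap G_2)\qquad\text{for some }g_2\in G_2 .$$
By Zariski density, $\Delta^\circ$ is normal in $G_2$, and the image of $\Delta$ in $G_2/\Delta^\circ$ is countable. In this quotient, the image of $A\cap G_2$ is covered by countably many cosets of a compact group. Each coset meets it at most once, so this image is trivial. As $G_2$ has no compact factors, $\Delta=G_2$. This completes the proof of Theorem \ref{main}. \qed

\section{Dichotomy for transverse groups}\label{sec.tr}

Let $\F_\theta=G/P_\theta$ be the flag manifold of type $\theta$. Let $\mu_\theta$, $\sigma_\theta$ and $\beta^\theta$ be the orthogonal projections of $\mu$, $\sigma$ and $\beta$ to $\fa_\theta$. The last two descend to $\F_\theta$, and conformal measures on $\F_\theta$ are defined using $\beta^\theta$. The group $\Ga$ is \emph{$\theta$-transverse} if $\alpha(\mu(\ga))\to\infty$ as $\ga\to\infty$ for each $\alpha\in\theta$, and any two distinct points of its limit set $\La_{\theta\cup\ii(\theta)}\subset\F_{\theta\cup\ii(\theta)}$ are transverse. Put
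$$\Ga_{W,R}=\{\ga\in\Ga:\op{dist}(\mu_\theta(\ga),W)<R\}.$$
In this section we redefine $w(\ga)=e^{-\psi(\mu_\theta(\ga))}$ and
$$D_r(\ga)=\{\zeta\in\F_\theta:\|\sigma_\theta(\ga,\zeta)-\mu_\theta(\ga)\|<r\}\qquad\text{for }\ga\in\Ga_{W,r}.$$
For other $\ga$ we set $D_r(\ga)=\emptyset$. Let $O_r(\ga)=\ga D_r(\ga)$, and define $\La_\theta^W$ by the right side of \eqref{limsup}. This set is $\Ga$-invariant, since replacing $(\xi,\ga)$ by $(h\xi,h\ga)$, for a fixed $h\in\Ga$, changes $\beta_\xi^\theta(e,\ga)$ and $\mu_\theta(\ga)$ by bounded amounts.

Fix a proximal irreducible representation of $G$ whose highest weight $\chi$ is a combination, with positive coefficients, of the fundamental weights $\om_\alpha$, $\alpha\in\theta$. We use the following standard facts (see \cite{BQ} and \cite[Sec. 3]{KZ1}).
\begin{itemize}
\item Points of $\F_\theta$ give lines and points of $\F_{\ii(\theta)}$ give hyperplanes. Two such points are transverse exactly when the line is not in the hyperplane.
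\item For a suitable Euclidean norm, $\log\|g\|=\chi(\mu(g))$ and $\log\|gv_\zeta\|=\chi(\sigma_\theta(g,\zeta))$, where $v_\zeta$ is a unit vector on the line of $\zeta$. Also $\om_\alpha(\mu_\theta(g)-\sigma_\theta(g,\zeta))\ge0$ for $\alpha\in\theta$. Hence
$$\|\sigma_\theta(g,\zeta)-\mu_\theta(g)\|\asymp\delta(g,\zeta):=\log\bigl(\|g\|/\|gv_\zeta\|\bigr).$$
\item If $\ga_j\to\infty$ in $\Ga$, then along a subsequence $\ga_j^{\pm1}\to x_\pm\in\La_{\theta\cup\ii(\theta)}$, and $\ga_j/\|\ga_j\|$ converges to an operator of rank one. Its image is the line of $x_+$ and its kernel is the hyperplane of $x_-$.
\end{itemize}

\subsection*{Proof of Theorem \ref{trans}}
The proof of Proposition \ref{exit} used only \eqref{limsup}, the invariance of that set, and (S1)--(S3). So it suffices to verify (S1)--(S3), with $\Ga_{W,R}$ in place of $\Ga_{\su,R}$.

(S1) is immediate. For (S2), note that $\nu\{\zeta:Tv_\zeta\ne0\}>0$ for each non-zero operator $T$, by irreducibility and Zariski density. By compactness and Fatou's lemma, there is $c>0$ such that $\nu\{\zeta:\|Tv_\zeta\|>c\}>c$ whenever $\|T\|=1$. This gives (S2).

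For (S3), let $\xi=\ga\zeta=\ga'\zeta'$ with $\zeta\in D_r(\ga)$ and $\zeta'\in D_r(\ga')$, and put $h=\ga^{-1}\ga'$. We claim that $\min(\delta(h,\zeta'),\delta(h^{-1},\zeta))$ is bounded in terms of $r$.

Suppose that both terms tend to infinity along a sequence, so that $h\to\infty$. Pass to a subsequence along which $\ga$, $h$ and $h^{-1}$, divided by their norms, converge to $T$, $T'$ and $T''$, and along which $v_\zeta\to v$. Then $Tv\ne0$ and $T''v=0$. If $\ga$ stays bounded, then $T$ is invertible. Otherwise we may assume $\ga\to\infty$. Since $\ker T\ne\ker T''$, the limits of $\ga^{-1}$ and $h$ are then distinct, and hence transverse. In both cases $TT'\ne0$, so $\|\ga'\|\asymp\|\ga\|\|h\|$. But the cocycle relation gives
$$\delta(h,\zeta')=\delta(\ga',\zeta')-\delta(\ga,\zeta)+\log\frac{\|\ga\|\|h\|}{\|\ga'\|},$$
which is bounded. This contradiction proves the claim.

Exchanging $\ga$ and $\ga'$ if necessary, we may assume that $\delta(h,\zeta')$ is bounded. Up to bounded errors, $\mu_\theta(h)$ then equals $\sigma_\theta(h,\zeta')=\sigma_\theta(\ga',\zeta')-\sigma_\theta(\ga,\zeta)$, and hence $\mu_\theta(\ga')-\mu_\theta(\ga)$. So $\mu_\theta(h)$ lies at bounded distance from $W$. Thus $\zeta'\in D_{r'}(h)$ for some $r'$ depending only on $r$, that is, $\ga^{-1}\xi\in O_{r'}(h)$. \qed

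\begin{Rmk}
Our $\La_\theta^W$ is the $W$-conical set of \cite{KOW}. In Hopf coordinates, their definition asks for a transverse pair of limit points $(\xi,\eta)$, elements $\ga_j\in\Ga$, and $v_j\to\infty$ in $W\cap\fa^+$, such that $\ga_j^{-1}(\xi,\eta)$ converges to a transverse pair and $\beta_\xi^\theta(e,\ga_j)-v_j$ is bounded. Either definition forces $\|\ga_j^{-1}v_\xi\|\to0$ and $\ga_j\to\xi$, so that $\ga_j^{-1}\eta$ and $\ga_j^{-1}$ have the same limit points in $\F_{\ii(\theta)}$. The pairs $\ga_j^{-1}(\xi,\eta)$ therefore stay uniformly transverse exactly when $\delta(\ga_j,\ga_j^{-1}\xi)$ is bounded. Finally, a vector of $\fa_\theta$ at bounded distance from $\mu_\theta(\ga_j)$ lies in $\fa^+$ for large $j$. The two definitions thus agree, and the balancedness hypotheses can be deleted from \cite[Thms. 1.1 and 1.3]{KOW}.
\end{Rmk}

\section{A counterexample for the full Weyl chamber}

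In this section we prove Theorem \ref{counter}. The group $\Ga$ will be a fiber product of two copies of a free subgroup of $\op{SL}_3(\br)$.

\subsection*{A free group}
Let $q_0=\op{diag}(e^3,e^{-1},e^{-2})$. Let $p_0\in\op{SL}_3(\br)$ be a regular unipotent element whose invariant flag is transverse to the attracting and repelling flags of $q_0$. For a large integer $b$, put $p=p_0^b$, $q=q_0^b$ and $\Ga_0=\langle p,q\rangle$.

A \emph{syllable} is a non-zero power of $p$ or of $q$. A \emph{word} is a product of syllables of alternating types, and its \emph{length} is the number of syllables. Let $\Omega$ be the space of infinite words. We write $\om_n$ for the prefix of length $n$ of $\om\in\Omega$, and $[\ga]$ for the set of infinite words with prefix $\ga$.

\begin{lemma}\label{pp}
There is $\e>0$ such that the following hold for all large $b$.
\begin{enumerate}
\item If the concatenation $\ga\ga'$ of two words is a word, then $\|\ga\ga'\|\ge\e\|\ga\|\|\ga'\|$.
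\item If $\ga$ has length $n$, then $\alpha(\mu(\ga))\ge n$ for both simple roots $\alpha$.
\item There is a continuous equivariant map $\xi$ from $\Omega$ to the limit set of $\Ga_0$ such that, for each $h\in\Ga_0$, we have $\mu(h\ga)-\mu(\ga)\to\sigma(h,\xi(\om))$ uniformly as the length of the common prefix of $\ga$ and $\om$ tends to infinity.
\item $\Ga_0$ is free on $p,q$, discrete and Zariski dense.
\end{enumerate}
\end{lemma}

\begin{proof}
This is the usual ping-pong argument. For a matrix $g$, let $\kappa(g)$ be the ratio of its second singular value to its first. Let $\mathsf l(g)$ and $\mathsf r(g)$ be its top left and right singular directions, and let $\op{dist}$ be the sine of the angle between two lines. If $|\langle\mathsf r(g),\mathsf l(h)\rangle|\ge\e$, then
\begin{gather*}
\|gh\|\ge\e\|g\|\|h\|,\qquad\kappa(gh)\le\e^{-2}\kappa(g)\kappa(h),\\
\op{dist}(\mathsf l(gh),\mathsf l(g))\le\kappa(g)/\e,\qquad\op{dist}(\mathsf r(gh),\mathsf r(h))\le\kappa(h)/\e .
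\end{gather*}
As $b\to\infty$, $\kappa$ tends to $0$ uniformly on syllables. By transversality there is $\e>0$ such that, for large $b$, $|\langle\mathsf r(x),\mathsf l(y)\rangle|\ge2\e$ for all syllables $x,y$ of different types.

By induction on the length $n$ of a word $\ga$, the directions $\mathsf l(\ga)$ and $\mathsf r(\ga)$ stay close to those of its first and last syllables, and $\kappa(\ga)\le e^{-n}$. Moreover, $\mathsf l$ varies by at most $e^{-n}/\e$ from $\mathsf l(\ga)$ on words with prefix $\ga$. The same holds for the inverse transposes. This gives (1)--(3), where $\xi(\om)$ is the limit of the singular flags of $\om_n$.

Freeness and discreteness follow from (2). The identity component of the Zariski closure of $\Ga_0$ contains $p$ and a power of $q$, so it is irreducible. The proper connected irreducible subgroups of $\op{SL}_3(\br)$ are orthogonal groups, and all their elements have the eigenvalue $1$. No non-trivial power of $q$ has this eigenvalue, so $\Ga_0$ is Zariski dense.
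\end{proof}

\subsection*{A conformal measure}
For $s\in(-3,0]$, consider the weight
$$w(\ga)=\|\ga\|^{-s}\|\ga^{-1}\|^{s-3/2}=e^{-\psi_s(\mu(\ga))},\qquad\psi_s(v)=sv_1+(s-\tfrac32)v_3 .$$
For $m\ge1$ we have
\begin{equation}\label{weights}
w(p^{\pm m})\asymp(bm)^{-3},\qquad w(q^m)=e^{-(s+3)bm},\qquad w(q^{-m})=e^{(s-9/2)bm}.
\end{equation}
By Lemma \ref{pp}(1), there is $C>1$, independent of $s$ and $b$, such that
\begin{equation}\label{qm}
C^{-1}w(\ga)w(\ga')\le w(\ga\ga')\le Cw(\ga)w(\ga')\quad\text{whenever $\ga\ga'$ is a word.}
\end{equation}
Let $Z_n(s)$ be the total weight of the words of length $2n$ that begin with a power of $q$. It is finite and continuous in $s$. By \eqref{qm}, the limit $\mathcal P(s)=\lim\frac1n\log Z_n(s)$ exists and $|\log Z_n(s)-n\mathcal P(s)|\le\log C$. In particular, $\mathcal P$ is continuous.

Fix $b$ so large that $CZ_1(0)<1$ and $C^4e^{-3b/2}\le1/3$. Then $\mathcal P(0)<0$, while $\mathcal P(s)\to\infty$ as $s\to-3$ by \eqref{weights}. Fix $s$ with $\mathcal P(s)=0$. From now on, implied constants may depend on $b$ and $s$. The words of any given length and initial type have total weight $\asymp1$.

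We now follow Patterson's construction. Let $\bP_j$ be the probability measure proportional to $w$ on the words of length at most $j$. The $\bP_j$-measure of the set of words with prefix $\ga$ is $\ll w(\ga)$, and it is $\gg w(\ga)$ for large $j$. Along a subsequence, these measures converge for all $\ga$. The syllables have finite total weight, so by dominated convergence the limits define a probability measure $\bP$ on $\Omega$ with
\begin{equation}\label{gibbs}
\bP[\ga]\asymp w(\ga).
\end{equation}
Let $h\in\Ga_0$ and let $\ga$ be longer than $h$. The words of any one length have $\bP_j$-measure $O(1/j)$. So $\bP[h\ga]/\bP[\ga]$ lies between the infimum and the supremum of $w(h\ga')/w(\ga')$ over the words $\ga'$ with prefix $\ga$. By Lemma \ref{pp}(3), $\nu_0=\xi_*\bP$ is $(\Ga_0,\psi_s)$-conformal.

\subsection*{A homomorphism with positive drift}
Let $m_n$ be the exponent of the $n$-th syllable of a $\bP$-random word. By \eqref{weights} and \eqref{gibbs}, there is $C'$ such that
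\begin{equation}\label{moment}
\mathbb E\bigl(|m_n|^{3/2}\ \big|\ \om_{n-1}\bigr)\le C'.
\end{equation}
For $m\ge1$, replacing a syllable $q^m$ by $q^{-m}$ multiplies the weight of a word by at most $C^4e^{-3b/2}\le1/3$. Hence $\bP[\ga q^{-m}]\le\frac13\bP[\ga q^m]$ whenever $\ga$ ends in a power of $p$. So the conditional mean of $m_n$ is at least $1/2$ when $\om_{n-1}$ ends in a power of $p$. It is at least $-C'$ in all cases.

Define a homomorphism $\tau:\Ga_0\to\mathbb Z$ by $\tau(p)=1$ and $\tau(q)=J$, where $J\ge2C'+8$ is an integer. The conditional means of two consecutive increments of $\tau(\om_n)$ add up to at least $4$. Martingale differences that are bounded in $L^{3/2}$ satisfy the strong law of large numbers \cite[Thm. 2.18]{HH}. Therefore
\begin{equation}\label{drift}
\liminf_{n\to\infty}\tau(\om_n)/n\ge2\qquad\text{for $\bP$-a.e. }\om .
\end{equation}

Call $\ga\in\Ga_0$ an \emph{$r$-visit} of a flag $k^+$, $k\in K$, if $d(k\exp(\fa^+)o,\ga o)<r$.

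\begin{lemma}\label{visit}
For $\bP$-a.e. $\om$ and all $r,B>0$, only finitely many $r$-visits $\ga$ of $\xi(\om)$ satisfy $\tau(\ga)\le B$.
\end{lemma}

\begin{proof}
Let $\ga$ be an $r$-visit, and let $v$ be a unit vector on the line of $\xi(\om)$. By \eqref{near}, $\|\ga\|\|\ga^{-1}v\|\ll1$, where constants may now depend on $r$. By Lemma \ref{pp}(3), $\|\ga^{-1}v\|=\lim_j\|\ga^{-1}\om_j\|/\|\om_j\|$.

Let $\om_n$ be the longest common prefix of $\ga$ and $\om$. Write
$$\om=\om_ny^l\om',\qquad\ga=\om_ny^k\ga',\qquad y\in\{p,q\},\quad k\ne l,$$
where $y^l$ is a syllable of $\om$, and $\ga'$ is empty or begins with the other type. Here $k=0$ occurs only if $\om_n$ or $\ga'$ is empty. Lemma \ref{pp}(1) gives
$$\|\ga'\|\,\|\ga'^{-1}\|\cdot\|y^k\|\,\|y^{l-k}\|\ll\|y^l\| .$$
Since $\|y^l\|\le\|y^k\|\|y^{l-k}\|$, the element $\ga'$ lies in a finite set depending only on $r$. Let $D$ be the distance from $k$ to the interval with endpoints $0$ and $l$. The ratio $\|y^k\|\|y^{l-k}\|/\|y^l\|$ equals $e^{5bD}$ if $y=q$, and it is $\gg D^2$ if $y=p$. So $D$ is bounded.

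Thus each $n$ accounts for finitely many visits, and these satisfy
$$\tau(\ga)\ge\min(\tau(\om_n),\tau(\om_{n+1}))-O(1).$$
The lemma follows from \eqref{drift}.
\end{proof}

\subsection*{Proof of Theorem \ref{counter}}
Put
$$\Ga=\{(\ga,\ga')\in\Ga_0\times\Ga_0:\tau(\ga)+\tau(\ga')=0\},\qquad\psi=\psi_s\oplus\psi_s,\qquad\nu=\nu_0\otimes\nu_0 .$$
The group $\Ga$ is discrete and is generated by $(p,p^{-1})$, $(qp^{-J},e)$ and $(e,qp^{-J})$. It is Zariski dense because it contains $[\Ga_0,\Ga_0]\times[\Ga_0,\Ga_0]$. Being normal in $\Ga_0\times\Ga_0$, it has the same limit set as that group. So $\nu$ is a $(\Ga,\psi)$-conformal measure supported on the limit set of $\Ga$.

If $(\xi_1,\xi_2)\in\La_{\mathsf{con}}$, then for some $r$ there are infinitely many $(\ga_1,\ga_2)\in\Ga$ such that each $\ga_i$ is an $r$-visit of $\xi_i$. By Lemma \ref{visit}, for $\nu$-a.e. $(\xi_1,\xi_2)$ the equation $\tau(\ga_1)+\tau(\ga_2)=0$ has only finitely many such solutions. Hence $\nu(\La_{\mathsf{con}})=0$.

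It remains to prove divergence. Let $\mathcal A_n$ be the set of words $\ga$ of odd length $j\in[n,2n)$ that begin, and hence end, with a power of $q$, and that satisfy
$$\tau(\ga)\ge n,\qquad\max_{i\le j}|m_i|<n,\qquad\sum_{i\le j}|m_i|\le Bn .$$
For the random word $\om_j$, the first condition fails with probability tending to $0$, by \eqref{drift}. By \eqref{moment} and Markov's inequality, the second fails with probability $O(n^{-1/2})$ and the third with probability $O(1/B)$. Fix $B$ large. Then $\bP(\om_j\in\mathcal A_n)\gg1$ for all large $n$ and all odd $j\in[n,2n)$. By \eqref{gibbs},
$$\sum_{\ga\in\mathcal A_n}w(\ga)\gg n .$$

For $\ga_1,\ga_2,\ga_3\in\mathcal A_n$, let $m=\tau(\ga_1)+\tau(\ga_2)+\tau(\ga_3)$, so that $3n\le m\le3JBn$. Then
$$(\ga_1p^{-m}\ga_2,\ \ga_3)\in\Ga .$$
Distinct triples give distinct elements, since $p^{-m}$ is the only syllable whose exponent has absolute value at least $n$. Let $\Sigma_n\subset\Ga$ be the set of these elements. By \eqref{weights} and \eqref{qm},
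$$\sum_{g\in\Sigma_n}e^{-\psi(\mu(g))}\gg n^{-3}\Bigl(\sum_{\ga\in\mathcal A_n}w(\ga)\Bigr)^3\gg1 .$$
For $g\in\Sigma_n$ we have $\|\mu(g)\|\ll n$, and $\alpha(\mu(g))\ge n$ for every simple root $\alpha$ by Lemma \ref{pp}(2). So all the sets $\mu(\Sigma_n)$ lie in one closed cone $\cC\subset\inte\fa^+\cup\{0\}$, and they leave every bounded set as $n\to\infty$. The series over $\{g\in\Ga:\mu(g)\in\cC\}$ therefore diverges. \qed

\begin{thebibliography}{99}

\bibitem{AS} J. Aaronson and D. Sullivan, \emph{Rational ergodicity of geodesic flows}, Ergodic Theory Dynam. Systems 4 (1984), 165--178.

\bibitem{Be1} Y. Benoist, \emph{Propri\'et\'es asymptotiques des groupes lin\'eaires}, Geom. Funct. Anal. 7 (1997), 1--47.

\bibitem{Be2} Y. Benoist, \emph{Propri\'et\'es asymptotiques des groupes lin\'eaires II}, Adv. Stud. Pure Math. 26 (2000), 33--48.

\bibitem{BQ} Y. Benoist and J.-F. Quint, \emph{Random walks on reductive groups}, Springer, 2016.

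\bibitem{Bo} A. Borel, \emph{Linear algebraic groups}, 2nd ed., Springer, 1991.

\bibitem{BLLO} M. Burger, O. Landesberg, M. Lee and H. Oh, \emph{The Hopf-Tsuji-Sullivan dichotomy in higher rank and applications to Anosov subgroups}, J. Mod. Dyn. 19 (2023); arXiv:2105.13930.

\bibitem{CZZ} R. Canary, T. Zhang and A. Zimmer, \emph{Patterson-Sullivan measures for transverse subgroups}, arXiv:2304.11515.

\bibitem{EK} M. Einsiedler and A. Katok, \emph{Invariant measures on $G/\Gamma$ for split simple Lie groups}, Comm. Pure Appl. Math. 56 (2003), 1184--1221.

\bibitem{FL} M. Fraczyk and M. Lee, \emph{Discrete subgroups with finite Bowen-Margulis-Sullivan measure in higher rank}, arXiv:2305.00610.

\bibitem{HH} P. Hall and C. C. Heyde, \emph{Martingale limit theory and its application}, Academic Press, 1980.

\bibitem{KOW} D. M. Kim, H. Oh and Y. Wang, \emph{Ergodic dichotomy for subspace flows in higher rank}, arXiv:2310.19976.

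\bibitem{KOW2} D. M. Kim, H. Oh and Y. Wang, \emph{Properly discontinuous actions, growth indicators, and conformal measures for transverse subgroups}, arXiv:2306.06846.

\bibitem{KZ1} D. M. Kim and A. Zimmer, \emph{Vector-valued horofunction boundaries and Patterson--Sullivan measures}, arXiv:2603.28693.

\bibitem{KZ2} D. M. Kim and A. Zimmer, \emph{Measurable boundary maps and Patterson--Sullivan measures for non-Borel Anosov groups on the Furstenberg boundary}, arXiv:2603.28694.

\bibitem{Kr} U. Krengel, \emph{Ergodic theorems}, de Gruyter, 1985.

\bibitem{LO} M. Lee and H. Oh, \emph{Dichotomy and measures on limit sets of Anosov groups}, arXiv:2203.06794.

\bibitem{Ni} P. Nicholls, \emph{The ergodic theory of discrete groups}, London Math. Soc. Lecture Note Ser. 143, Cambridge Univ. Press, 1989.

\bibitem{Qu} J.-F. Quint, \emph{Mesures de Patterson-Sullivan en rang sup\'erieur}, Geom. Funct. Anal. 12 (2002), 776--809.

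\bibitem{Ro} T. Roblin, \emph{Ergodicit\'e et \'equidistribution en courbure n\'egative}, M\'em. Soc. Math. Fr. 95 (2003).

\bibitem{Su} D. Sullivan, \emph{The density at infinity of a discrete group of hyperbolic motions}, Publ. Math. IH\'ES 50 (1979), 171--202.

\bibitem{Tu} P. Tukia, \emph{The Poincar\'e series and the conformal measure of conical and Myrberg limit points}, J. Anal. Math. 62 (1994), 241--259.

\end{thebibliography}

\end{document}
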